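\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,array}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremn}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newtheorem{case}{Case}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\Vh}[1]{VSP(F,#1)}
\newcommand{\gen}[1]{\langle #1\rangle}

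\begin{document}

\title[Rational connectedness of VSP]{The threshold for rational connectedness of\\ Varieties of Sums of Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The variety $VSP(F,h)$ parametrizes the ways of writing a general form $F$ of degree $d$ in $n+1$ variables as a sum of $h$ powers. For all but finitely many pairs with $n\geq3$ and $d\geq n+2$ we determine for which $h$ it is rationally connected. This happens above the value $\binom{n+d}{n}-(n+1)^2/d$. At that value the variety is not uniruled, and below it the variety is of general type. This corrects a theorem of Massarenti and Mella.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a general homogeneous polynomial of degree $d$ in $n+1$ variables, and let $M=\binom{n+d}{n}$ be the number of its coefficients. Waring's problem for $F$ concerns the expressions
$$F=L_1^d+\ldots+L_h^d$$
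with $L_i$ linear and $h\leq M$. Sylvester and Hilbert found cases with a single solution, and Alexander and Hirschowitz, \cite{AH}, determined the least $h$ for which a solution exists. The closure of the set of solutions in the Hilbert scheme of points is the \textit{Variety of Sums of Powers} $\Vh{h}$. Beginning with Mukai, several of these varieties have been described explicitly, see \cite{RS}. Massarenti and Mella, \cite{MM}, started the study of their birational type in arbitrary degree and dimension. Here is a sample of known results.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Range & $\Vh{h}$ & Reference\\
\hline
$(d,n,h)=(4,2,6)$ & Fano threefold & \cite{Mu1}\\
$(d,n,h)=(6,2,10)$ & $K3$ surface & \cite{Mu2}\\
$(d,n,h)=(3,5,10)$ & symplectic fourfold & \cite{IR}\\
$d=2$ & unirational & \cite{MM}\\
$h\geq M-n/d$ & rationally connected components & \cite{Ma}\\
\hline
\end{tabular}
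\end{center}

The main theorem of \cite{MM} asserts much more: if $0<k<n$ and $k+1$ divides $M-1$, then the components of $\Vh{h}$ are rationally connected for $h\geq (M-1)/(k+1)$. Our purpose is to find the exact range of rational connectedness. It turns out to be quite different. We first enlarge the range of \cite{Ma}.

\begin{theoremn}\label{thn:1}
Let $n\geq2$ and $d\geq n+1$. If $M-\frac{(n+1)^2}{d}<h\leq M$, then $\Vh{h}$ is irreducible and rationally connected.
\end{theoremn}

Our main result says that this bound is optimal, and describes what happens for every other $h$.

\begin{theoremn}\label{thn:2}
Let $n\geq3$ and $d\geq n+2$, and assume that $n\geq24$ or $d\geq320$.
\begin{itemize}
\item[a)] If $h<M-\frac{(n+1)^2}{d}$, then every irreducible component of $\Vh{h}$ is of general type.
\item[b)] If $h=M-\frac{(n+1)^2}{d}$, then $\Vh{h}$ is irreducible, and it is neither uniruled nor of general type.
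\end{itemize}
\end{theoremn}

In particular the assertion of \cite{MM} is false. For $(n,d)=(3,320)$ the number $M=5564321$ is odd, so it predicts rational connectedness for $h\geq(M-1)/2$. In fact $\Vh{h}$ is of general type up to $h=M-1$.

The condition $d\geq n+2$ says that the hypersurface $(F=0)$ is of general type. Within this range Theorem \ref{thn:2} leaves out finitely many pairs with $n\geq3$. We do not prove optimality for those pairs, nor for $d\leq n+1$ or $n=2$.

The heart of the proof is Theorem \ref{th:lct}, a lower bound for the log canonical threshold of the multivariate Vandermonde determinant. Thresholds of this kind were introduced by Berman, \cite{Be}, under the name of Gibbs stability. Fujita, \cite{Fu}, treated $\P^1$, and Andreasson, Berman and Svensson, \cite{ABS}, considered the restriction to nondegenerate configurations. We need a bound in fixed degree. To get it we exchange the points of an extremal configuration until they all degenerate in the same way. Then we differentiate along the parameters of the degeneration, an idea that goes back to \cite{EKL}. Section \ref{sec:gt} turns the bound into positivity of the canonical class. Theorem \ref{thn:1} is proved in Section \ref{sec:rc}, independently of Sections \ref{sec:val}--\ref{sec:gt}.

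\section{Notation and Preliminaries}\label{sec:pre}

The ground field is $\C$. Let $\P^n$ be the projective space of linear forms, $R_e$ the space of forms of degree $e$ on it, and $M_e=\dim R_e$. We put
$$m=n+1,\qquad M=M_d,\qquad \gamma=m/d,\qquad \sigma=M/\gamma.$$
Thus $\sigma$ is the sum of the exponents of one variable over all monomials of degree $d$. We write $\det_e$ for the determinant obtained by evaluating the monomials of degree $e$ at $M_e$ points.

Apolarity makes $F$ a linear functional on $R_d$. For $x=(x_1,\ldots,x_h)$ let $I_x\subset R_d$ be the space of forms vanishing at the $x_i$. Then $F$ is a combination of the powers $x_i^d$ if and only if $F(I_x)=0$.

\begin{definition}
The variety $\Vh{h}\subset\Hilb_h(\P^n)$ is the closure of the set of $\{x_1,\ldots,x_h\}$ such that the $x_i^d$ are linearly independent and $F$ is a combination of them with nonzero coefficients.
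\end{definition}

For $1\leq c\leq n$, a general $c$-dimensional subspace of $R_d$ is the degree $d$ part of the ideal of a smooth complete intersection. Hence the space $I_x$ of $M-c$ general points is a general subspace.

We use freely the semicontinuity of log canonical thresholds and inversion of adjunction, see \cite{Ko}. The \textit{threshold} of a form is the log canonical threshold of its zero divisor. We also need three results.

\begin{itemize}
\item[-] A variety fibred over a rationally connected base, with rationally connected general fibre, is rationally connected, \cite{GHS}.
\item[-] A Fano variety with klt singularities is rationally connected, \cite{Zh}.
\item[-] Let $f:X\to P$ be a surjective morphism of smooth projective varieties with connected fibres. Let $B\geq0$ satisfy $K_X+B\sim_\Q0$, with $(X,B)$ klt over the generic point of $P$. For a prime divisor $G$ on a model of $P$ let $\tau_G$ be the log canonical threshold of the pull back of $G$, with respect to $(X,B)$, over the generic point of $G$. Then $-K_{P'}-\sum_G(1-\tau_G)G$ is nef on every sufficiently high model $P'$ of $P$. This is due to Kawamata and Ambro, \cite[Theorem 0.2]{Am}.
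\end{itemize}

\begin{lemma}\label{le:count}
\begin{itemize}
\item[i)] Let $\Sigma\subset R_d$ be a closed cone of codimension $C$. The $j$-tuples lying on a nonzero member of $\Sigma$ have codimension at least $C-(M-j)+1$ in $(\P^n)^j$.
\item[ii)] Let $1\leq\kappa\leq d/n$ be an integer. The forms of threshold less than $1/\kappa$, together with $0$, are a closed cone of codimension at least $(\kappa+1)^n-n$.
\end{itemize}
\end{lemma}
\begin{proof}
The tuples in i) depend on at most $M-C-1+j(n-1)$ parameters. For ii) fix a point and affine coordinates centred at it. A nonzero polynomial of degree at most $\kappa$ in each variable degenerates, by scaling the variables, to one of its monomials. So its threshold at the point is at least $1/\kappa$. Hence the cone of forms with smaller threshold at the point meets a linear space of dimension $(\kappa+1)^n$ only in $0$. Now let the point move.
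\end{proof}

\section{A valuative Viewpoint on \textit{VSP}}\label{sec:val}

We shall compute log discrepancies on $(\P^n)^h$ one point at a time. This section sets up the language.

Let $\E$ be the algebraic closure of $\C(t)$, with a valuation $v$ extending the $t$-adic one. An \textit{admissible field} is an algebraically closed valued extension $E$ of $\E$ whose transcendence degree over $\E$ is finite and equal to that of the residue field $\bar E$ over $\C$. Its value group is $\Q$. We write $O_E$, or simply $O$, for the valuation ring, and a bar denotes reduction. Algebraically closed fields between $\E$ and $E$ are admissible. The algebraic closure of $E(x)$ is denoted by $E\gen{x}$. All fields named $E$, $E'$, $E_i$ below are admissible.

An extension $E\subset E'$ is algebraic and unramified over $E(z_1,\ldots,z_p)$, where the $z_i$ lift a residual transcendence basis. Therefore the $E$-derivations of $E'$ preserving $O_{E'}$ form a free module $\D(E'/E)$ with basis $\partial/\partial z_i$. For a tower of extensions we get, after extending scalars, the exact sequence
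\begin{equation}\label{eq:ex}
0\to\D(E''/E')\to\D(E''/E)\to\D(E'/E)\to0 .
\end{equation}
Every finite dimensional $E$-subspace of $E'$ has an orthonormal basis, that is a basis of units whose reductions are independent over $\bar E$. See \cite{BGR} for these facts on normed spaces. Lengths of modules are normalized so that $O/t^sO$ has length $s$.

\begin{definition}
Let $X$ be a product of projective and affine spaces, and let $x\in X(O_{E'})$ be generic over $E$, meaning that its affine coordinates are algebraically independent over $E$. The vectors $Dx$, with $D\in\D(E'/E)$, form a lattice $T(x/E)\subset x^*T_X$. Its colength is denoted by $A(x/E)$. We put $A(x)=A(x/\E)$.
\end{definition}

We call $x$ \textit{independent} of $E'$ over $E$ if the residue fields of $E\gen{x}$ and $E'$ are linearly disjoint over $\bar E$. Given $x$ and $E\subset E'$, the tensor product norm produces a point $x'$, independent of $E'$ over $E$, that defines the same valuation on $E(X)$ as $x$. We call $x'$ an \textit{independent copy} of $x$. The valuation it defines on $E'(X)$ is unique. A \textit{Gauss point} is a point whose reduction is generic over the residue field of everything chosen before. It has $A=0$. Points of $\P^n$ are always represented by primitive vectors, that is integral vectors with nonzero reduction.

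\begin{lemma}\label{le:A}
For points generic over the fields that appear, the following hold.
\begin{itemize}
\item[a)] $A(x,y/E)=A(x/E)+A(y/E\gen{x})$.
\item[b)] If $E\subset E'$ then $A(x/E)\leq A(x/E')$, with equality if and only if $x$ is independent of $E'$ over $E$.
\item[c)] If $\varphi$ is defined over $O_E$ and smooth at $\bar x$, then $A(\varphi(x)/E)\leq A(x/E)$. In particular $A(x/E)\geq\sum v(f_i(x))$ when the $f_i$ have independent differentials at $\bar x$.
\item[d)] If $g\in GL_m(E)$ and $gx'=t^sx$ with $x,x'\in\P^n$, then
$$A(x/E)=A(x'/E)+v(\det g)-ms.$$
\item[e)] $A(x)$ is at least the log discrepancy of the valuation induced on $\C(X)$. Every divisorial valuation with rational values arises in this way with equality, by taking its Gauss extension to $\C(X)(t)$ with $v(t)=1$.
\item[f)] If $\beta$ is a primitive form over $O_E$ and $\bar\beta$ has threshold at least $1/\kappa$, then $v(\beta(x))\leq\kappa A(x/E)$.
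\item[g)] Let $f$ be a polynomial over $E$, and let $x$ minimize $A(\cdot/E)-\lambda v(f(\cdot))$ among integral points of an affine space. Rescale $f(x)$ and the volume form $dx$ by powers of $t$ so that they have nonzero reductions $\bar f$ and $\bar\omega$ on the residue field of $E(x)$. Then
$$\ord\bar\omega+1\geq\lambda\ord\bar f$$
for every divisorial valuation $\ord$ of that field over $\bar E$ which is nonnegative on the coordinates of $\bar x$.
\end{itemize}
\end{lemma}
\begin{proof}
Part a) follows from (\ref{eq:ex}). In b) we have $T(x/E')\subset T(x/E)$. Equality means that the derivations $\partial/\partial z_i$ of $E\gen x$, extended $E'$-linearly, still preserve the valuation ring. This happens exactly when the $\bar z_i$ stay algebraically independent over $\bar E'$. For c), the surjection $d\varphi$ maps one lattice onto the other, and $v(Df)\geq v(f)$. Part d) is the Jacobian of a projectivity.

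For e), compute on a model where the valuation is a multiple of the order along a divisor $(\tau=0)$, and use $v(D\tau)\geq v(\tau)$. For the Gauss extension, $\tau/t^{v(\tau)}$ and coordinates along the divisor give a residual transcendence basis, whence equality.

Finally write $E$ as the algebraic closure of a function field $\C(B)\ni t$, containing all coefficients, on which $v$ is a multiple of the order along a divisor $G$. The same local computation shows that $A(x/E)$ is the log discrepancy of $v$ for the pair $(X\times B,X\times G)$. So f) is inversion of adjunction. Part g) is adjunction. Indeed, on a suitable log resolution $v$ and $\ord$ define a stratum of codimension two. The monomial valuations $v_\eta$ at this stratum close to $v$ satisfy $v_\eta(f)=v(f)+\eta\ord\bar f$ and $A(v_\eta)=A(v)+\eta(\ord\bar\omega+1)$.
\end{proof}

For $j\leq M$ let $V(x_1,\ldots,x_j)$ be the least valuation of a maximal minor of the matrix that evaluates the monomials of degree $d$ at these points. For $j=M$ it is $v(\det_d)$. We have
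\begin{equation}\label{eq:V}
V(x_1,\ldots,x_j)-V(x_1,\ldots,x_{j-1})=\min_\beta v(\beta(x_j)),
\end{equation}
where $\beta$ runs over the primitive forms vanishing at $x_1,\ldots,x_{j-1}$. Adding Gauss points does not change $V$.

These numbers compute the canonical class of $\Vh{h}$. Let $\pi:S\to\Sym^h\P^n$ be a projective resolution on which $x\mapsto I_x$ extends to a subbundle $\mathcal I\subset R_d\otimes\mathcal O_S$. Then $F$ is a general section of the globally generated bundle $\mathcal I^\vee$. Its zero locus $Y_F$ is smooth, and $K_{Y_F}$ is the restriction of $K_S+\det\mathcal I^\vee$. The $Y_F$ are the fibres over $R_d^\vee$ of a vector bundle on $S$, which is irreducible. Hence $Y_F$ is birational to $\Vh{h}$, and monodromy permutes its components transitively.

Let $H$ be the class on $\Sym^h\P^n$ that pulls back to $\mathcal O(1,\ldots,1)$. For $n\geq2$ the quotient map is \'etale in codimension one. A prime divisor $G\subset S$ gives a configuration $x_G$ by Gauss extension of $\ord_G$, and
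\begin{equation}\label{eq:K}
K_S+\det\mathcal I^\vee\sim_\Q(d-m)\pi^*H+\sum_G\bigl(A(x_G)-V(x_G)-1\bigr)G .
\end{equation}

\section{Exchanging points in the Vandermonde determinant}\label{sec:lct}

\begin{theorem}\label{th:lct}
Let $n\geq3$.
\begin{itemize}
\item[i)] If $d\geq m$ and $M\geq24m$, the log canonical threshold of $\det_d$ on $(\P^n)^M$ is at least $\gamma(1-m/M)$.
\item[ii)] Let $d>m$ and $M\geq1000m^4$. Put $q=\lfloor M/24m^2\rfloor$ and $\epsilon=1/200m^3$. On the open set of configurations containing $q$ disjoint bases of $\C^m$, the log canonical threshold of $\det_d$ is at least $(1+\epsilon)\gamma$.
\end{itemize}
\end{theorem}

We treat both parts together. Put $k=0$ in i) and $k=qm$ in ii), and let $N=M-k$. Write a configuration as $(J,y_1,\ldots,y_N)$, where $J$ has $k$ points, and require that $\bar J$ be a sequence of bases. Let $\lambda$ be the log canonical threshold on this open set. Both bounds are smaller than $1$, so we may assume $\lambda<1$. By Lemma \ref{le:A} e), every such configuration has $A\geq\lambda V$, and some have $A=\lambda V>0$. We call the latter \textit{extremal}. Put $E=\E\gen J$.

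\begin{proposition}\label{pro:ex}
There are an extremal configuration and a field $E'\supset E$ such that $y_1,\ldots,y_N$ are successive independent copies over $E'$ of a single point $y$, and $A(y_N/E\gen{y_1,\ldots,y_{N-1}})=A(y/E')$.
\end{proposition}
\begin{proof}
Start with any extremal configuration. Let $E_j=E\gen{y_l: l\neq j}$ and $a_j=A(y_j/E_j)$. Let $y_j'$ be a copy of $y_j$ over $E_j$, independent of everything chosen so far. For $i\neq j$, replace $y_i$ by $y_j'$, and let $p_{ij}$ be the resulting change of $V$. The change of $A$ is $A(y_j'/E_i)-a_i$. Hence
\begin{equation}\label{eq:move}
\lambda p_{ij}\leq A(y_j'/E_i)-a_i\leq a_j-a_i .
\end{equation}

We claim that $p_{ij}+p_{ji}\geq0$. Let $\phi=(\beta_0,\beta_1)$ be a basis of the forms vanishing at the other $M-2$ points. As a function of the two remaining points, $\det_d$ is a constant times $\phi(y_i)\wedge\phi(y_j)$. The quantity
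$$\delta(z,z')=v(\phi(z)\wedge\phi(z'))-v(\phi(z))-v(\phi(z'))$$
is the order of contact in $\P^1$, and satisfies the ultrametric inequality. As $y'_j$ is a copy of $y_j$ over $E_j$, we have $v(\phi(y_j'))=v(\phi(y_j))$ and $\delta(y_i,y_j')=\delta(y_i,y_j)$. So $\delta(y_j',y_j)\geq\delta(y_i,y_j)$, that is $p_{ij}\geq v(\phi(y_j))-v(\phi(y_i))$. The claim follows.

Adding (\ref{eq:move}) for $(i,j)$ and $(j,i)$, we see that all its inequalities are equalities. Thus the new configuration again has $A=\lambda V$. Moreover, by Lemma \ref{le:A} b), $y_j'$ is independent over $E_i$ of everything chosen before it. Hence a further independent copy of $y_j'$ over $E_i$ is also an independent copy of $y_j$ over $E_j$.

We can therefore repeat the move, each time copying the newest point, until all $N$ original points are replaced. Take for $E'$ the field generated by the original configuration. It remains to ensure $A>0$. This is clear if $A(J)>0$. Otherwise $\sum a_j>0$ by Lemma \ref{le:A} a) and b), and we start from an index with $a_j>0$.
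\end{proof}

For $y\in\P^n$ generic over $E'$, let $\nu_1\geq\ldots\geq\nu_n\geq0$ be the valuations of the elementary divisors of $T(y/E')$, and put $\nu(y)=\nu_1+\nu_2+\nu_3$. Let $\Lambda$ be the lattice of forms $\beta$ of degree $d$ over $E'$ with $v(\beta(y))\geq0$, and let $W(y)$ be the length of $\Lambda/(R_d\otimes O)$. We call $y$ \textit{balanced} if $\bar y$ lies on no hyperplane defined over $\bar E'$.

\begin{lemma}\label{le:W}
If $y$ is balanced, then $\gamma W(y)\leq M\bigl(A(y/E')-\frac{13}{36}\nu(y)\bigr)$.
\end{lemma}
\begin{proof}
Take independent copies $p_0,\ldots,p_n$ of $y$ and extend scalars. Their reductions form a basis, so we may take them as coordinate points.

Let $T_i=T(p_i/E')$. Products of derivations in $\D(E'\gen{p_i}/E')$ are differential operators at $p_i$ that take integral values on $\Lambda$. Hence the lowest Taylor term at $p_i$ of any $\beta\in\Lambda$ lies in $\Sym T_i^\vee$. Order the affine coordinates $u_1,\ldots,u_n$ at $p_i$ in any way. The other $p_j$ are balanced and independent, so their directions are transversal to the flag defined by $T_i$. Thus $T_i^\vee$ has a basis
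$$t^{-\nu_l}\Bigl(u_l+\sum_{l'>l}c_{ll'}u_{l'}\Bigr),\qquad c_{ll'}\in O.$$
So if $u^b$ is the lexicographically largest monomial of that Taylor term, its coefficient has valuation at least $-\sum b_l\nu_l$.

For a monomial with exponents $(\alpha_0,\ldots,\alpha_n)$, let $j=\max(\alpha_0,\ldots,\alpha_3)$ and let $i$ be the first index where the maximum is attained. Group the monomials into blocks according to $(j,i)$, and order the blocks by decreasing $j$, then increasing $i$. If a form involves only the block $(j,i)$ and later ones, its component in that block, when nonzero, is its lowest Taylor term at $p_i$.

We bound the contribution of each block to $W(y)$ by the estimate above. We put first the three variables with index in $\{0,1,2,3\}\setminus\{i\}$, and average over their six orderings. This gives
$$W(y)\leq\frac{\nu(y)}3\Bigl(4\sigma-\sum_\alpha\max(\alpha_0,\ldots,\alpha_3)\Bigr)+\sigma\sum_{l\geq4}\nu_l .$$
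A uniformly random exponent $\alpha$ is obtained by choosing $\theta$ uniformly in the standard simplex and then making $d$ independent draws with law $\theta$. By Jensen's inequality the mean of $\max(\alpha_0,\ldots,\alpha_3)$ is at least $d$ times that of $\max(\theta_0,\ldots,\theta_3)$, which is $(1+\frac12+\frac13+\frac14)/m$. So the sum over $\alpha$ is at least $\frac{25}{12}\sigma$, and the lemma follows.
\end{proof}

Over $E'$ the number $A$ of the $N$ copies is $N$ times that of one. Over a smaller field it drops, because the degeneration of $y$ has parameters. Extremality bounds this drop. The constant $\frac13$ that we obtain is just below $\frac{13}{36}$.

\begin{proposition}\label{pro:mod}
In the situation of Proposition \ref{pro:ex}, let $g\in GL_m(E')$, and put $y'=g^{-1}y$ and $y_i'=g^{-1}y_i$ in $\P^n$. Then
$$A(y'_1,\ldots,y'_N/E\gen g)\geq NA(y'/E')-\tfrac13M\nu(y').$$
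\end{proposition}
\begin{proof}
Work in an affine chart where $y$ is integral. Let $\mathcal R$ be the ring of reductions of the polynomials in $y$, over $E'$, of nonnegative valuation. Its fraction field is the function field of an $n$-fold $Y$ over $\bar E'$. The forms of degree $d$ vanishing at $J$ give a subspace $\bar U\subset\mathcal R$ of dimension $N$. Let $\bar\omega$ be the reduction of the rescaled volume form. Each $y_i$ defines a point of $Y$, and these are independent generic points.

Let the $E$-derivations of $E'$ act on $E'(y)$ through the coefficients. Consider those that preserve the valuation ring of $E'(y)$ and map $O_{E'}$ into its maximal ideal. Their reductions form a Lie algebra $\fu$ of vector fields on $Y$. It preserves $\bar U$ and $\bar\omega$, and kills the coordinates of $\bar y$.

Iterating such a derivation sends the coefficients of any polynomial to zero in the valuation topology. So $\fu$ acts by nilpotent operators on the reduction of the polynomials of any bounded degree, and the action is faithful when the bound is large. Thus $\fu$ is finite dimensional and nilpotent, and acts locally nilpotently on $\mathcal R$. This remains true after extending scalars, which we do freely. For $0\neq\xi\in\fu$ there is then a rational function $s$ with $\xi=\partial/\partial s$, such that the elements of $\mathcal R$ are polynomials in $s$ over the field of invariants of $\xi$, see \cite[Chapter 1]{Fr}. Moreover $\bar\omega=ds\wedge\omega_0$ with $\omega_0$ defined on that field.

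The numbers $e_j=A(y_{j+1}/E\gen{y_1,\ldots,y_j})$ are nondecreasing, and $e_{N-1}$ equals $a:=A(y/E')$.

\begin{claim}\label{cl:deg}
Let $e_j=a$ and $0\neq\xi\in\fu$. For a basis $\bar\beta_l$ of $\bar U$, the determinant $\det(\bar\beta_l(y_i))$ has degree greater than $N-j$ in the variables $s(y_{j+1}),\ldots,s(y_N)$.
\end{claim}

Fix $J,y_1,\ldots,y_j$. By extremality the last $N-j$ points minimize $A-\lambda v(\det_d)$ over $E\gen{y_1,\ldots,y_j}$. Passing to $E'\gen{y_1,\ldots,y_j}$, or to an independent extension of it, does not change their $A$ and does not lower that of any other point. So they are still minimizing. Apply Lemma \ref{le:A} g) to the hyperplane at infinity in the $N-j$ variables. The volume form has a pole of order $N-j+1$ there, so $\lambda$ times the degree is at least $N-j$. As $\lambda<1$, the claim follows.

With $j=N-1$ we get a single element of $\bar U$ that is not killed by $\xi^2$ for any $\xi\neq0$. Hence
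\begin{equation}\label{eq:dimu}
\dim\fu\leq N,\qquad \xi^2\bar U\neq0\ \text{ for all }\xi\neq0 .
\end{equation}

Next we relate $\fu$ to the drop of $A$. Take a basis $D_l$ of $\D(E'/E\gen g)$. Extend each $D_l$ to a derivation preserving the valuation ring of $E'(y')$, and put $\theta_l=D_ly'$. We choose the basis so that the $\theta_l$ are orthogonal for the norm with unit ball $T=T(y'/E')$. Let $\delta_l\geq0$ be least with $t^{\delta_l}\theta_l\in T$. The derivation $D_l-\theta_l$ is $D_l$ acting through the coefficients. So for $\delta_l>0$ the reductions $\xi_l$ of $t^{\delta_l}\theta_l$ lie in $\fu$, and they are linearly independent. By (\ref{eq:ex}), the lattice $T(y'_1,\ldots,y_N'/E\gen g)$ is generated by $\bigoplus T(y_i'/E')$ and the vectors $(\theta_l(y_i'))_i$. Therefore
\begin{equation}\label{eq:drop}
A(y'_1,\ldots,y'_N/E\gen g)\geq NA(y'/E')-\sum\delta_l .
\end{equation}

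For a subalgebra $\fv\subset\fu$, let $k(\fv)$ be the least number of general points of $Y$ at which no nonzero element of $\fv$ vanishes simultaneously. Put $k_0=k(\fu)$.

\begin{claim}\label{cl:k0}
We have $k_0\leq M/3$.
\end{claim}

Use the construction above with $g=1$. If $e_j<a$, some integral combination of the $\theta_l$ lies in $T$ at $y_1,\ldots,y_j$ but not at $y_{j+1}$. Its leading term is a nonzero element of $\fu$ vanishing at $j$ general points. So $e_j=a$ for $j\geq k_0$.

Let $\xi\neq0$, and let $\rho\geq2$ be the largest integer with $\xi^\rho\bar U\neq0$. A Jordan block of $\xi$ on $\bar U$ of rank $r\leq\rho$ contributes at most $r(r+1)/2$ to the degree in Claim \ref{cl:deg}. Hence
\begin{equation}\label{eq:rk}
\tfrac{\rho+1}2\rk(\xi|_{\bar U})\geq N-k_0 .
\end{equation}

We now find a field $\xi$ of small rank. We may assume $k_0>m$. Given $\fv$, put $j=k(\fv)-1$ and take general points $p_0,\ldots,p_j$ of $Y$. Let $\eta_i$ be a general element of $\fv$ vanishing at all of them except $p_i$. A bracket of two $\eta_i$ vanishes at $j-1$ general points. So either the $\eta_i$ commute, or $k([\fv,\fv])\geq k(\fv)-1$.

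The derived length of $\fu$ is at most $n$. Indeed $\fu$ acts on the ring of invariants of a nonzero central element $\zeta$, which has transcendence degree $n-1$. The kernel of this action consists of multiples $f\zeta$ with $\zeta f=0$, so it is abelian, and induction applies. Going down the derived series, we find $\fv$ with commuting $\eta_i$ and $j\geq k_0-n$.

By symmetry all the $\eta_i$ have the same $\rho$. Consider on $\bar U$ the functionals
$$\beta\mapsto(\eta_i^r\beta)(p_i),\qquad 1\leq i\leq j,\quad 0\leq r<\rho .$$
By commutativity, those with index $i$ vanish on $\eta_l\bar U$ for $l\neq i$. They are independent on $\eta_i\bar U$: choose $\beta$ with $(\eta_i^\rho\beta)(p_i)\neq0$ and evaluate on $\eta_i\beta,\ldots,\eta_i^\rho\beta$. So all $\rho j$ functionals are independent, and $\eta_0$ has rank at most $N-\rho j$. Now (\ref{eq:rk}) gives
$$\tfrac{\rho+1}{2}(N-\rho j)\geq N-j-n,\quad\text{that is}\quad(\rho+2)j\leq N+\tfrac{2n}{\rho-1}.$$
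Thus $k_0\leq N/4+2n\leq M/3$, which proves the claim.

To conclude, fix $\tau\geq0$ and let $r(\tau)$ be the number of $i$ with $\nu_i>\tau$, for the point $y'$. The $\theta_l$ are integral, so the $\xi_l$ with $\delta_l>\tau$ span at most $r(\tau)$ dimensions at a general point of $Y$. By (\ref{eq:dimu}) and Claim \ref{cl:k0}, their number is at most
$$\min(N,k_0r(\tau))\leq\tfrac13M\min(3,r(\tau)).$$
Integrating over $\tau$ gives $\sum\delta_l\leq\frac13M\nu(y')$, and (\ref{eq:drop}) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lct}]
Take the configuration of Proposition \ref{pro:ex}, with its numbers $A$ and $V$. Let $\Gamma\subset O^m$ be the smallest lattice defined over $E'$ that contains $y$. Let the columns of $g$ be a Gauss point of $\Gamma^m$, and put $b=v(\det g)$. The matrix $g$ is integral with nonzero reduction. As a point of affine space, its number $A$ over everything chosen before is $mb$. By Lemma \ref{le:A} a) and b),
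$$A\geq A(J,y_1,\ldots,y_N/\E\gen g)-mb .$$

Adjoin $g$ to $E'$. The vector $y'=g^{-1}y$ is primitive and balanced. Write $a'=A(y'/E')$, $W=W(y')$ and $\nu=\nu(y')$, so that $\nu\geq3a'/m$. For $x_i\in J$ define $x_i'$ and $s_i\geq0$ by $gx_i'=t^{s_i}x_i$. Let $J'=(x_i')$ and $A_J=A(J'/\E\gen g)$. The number $V'$ of the new configuration satisfies
$$\gamma V=Mb-m\sum s_i+\gamma V',\qquad V'\leq V(J')+W .$$
The first relation holds because $g$ acts on $R_d$ with determinant $(\det g)^\sigma$. For the second, take an orthonormal basis, with respect to $y'$, of the forms vanishing at $J'$. Its determinant at the independent copies $y_i'$ is a unit.

By Lemma \ref{le:A} d), the difference between $A(\cdot/\E\gen g)$ and $\gamma V$ is the same for the two configurations. Lemma \ref{le:W}, Proposition \ref{pro:mod} and $k\leq M/24m$ give
$$A(y_1',\ldots,y_N'/E\gen g)-\gamma W\geq\frac{M\nu}{36}-ka'\geq\frac{Ma'}{24m}\geq\frac{\gamma W}{24m}.$$
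Therefore
\begin{equation}\label{eq:main}
A-\gamma V\geq A_J-\gamma V(J')+\frac{\gamma W}{24m}-mb .
\end{equation}
If $J$ is empty then $\gamma V\geq Mb$, and (\ref{eq:main}) proves i).

For ii) put $e=d-\lfloor d/m\rfloor$. Then $e\geq m$ and $1-\frac1m\leq\frac ed\leq1-\frac1{2m}$. So $M_e\geq(e/d)^nM\geq M/3\geq k$. Multiplying by a power of a general linear form shows that $V(J')$ is at most the analogous number in degree $e$. Complete $J'$ by Gauss points and apply i) in degree $e$. We get
$$\gamma V(J')\leq\frac{1-1/2m}{1-3m/M}\,A_J\leq\Bigl(1-\frac1{3m}\Bigr)A_J .$$

A primitive row of $g$ has valuation at least $s_i$ at $x_i'$, so $A_J\geq\sum s_i$ by Lemma \ref{le:A} c). Taking determinants, the sum of the $s_i$ over each basis in $J$ is at least $b$. Hence $A_J\geq qb$. Since $q\geq6m^2$ and $M/q\leq25m^2$, we obtain
$$A-\gamma V\geq\frac{A_J}{6m}+\frac{\gamma W}{24m},\qquad \gamma V\leq26m^2A_J+\gamma W .$$
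Thus $A-\gamma V\geq\gamma V/156m^3$, and ii) follows.
\end{proof}

\section{General Type Results}\label{sec:gt}

\begin{convention}
In this section $n$ and $d$ are as in Theorem \ref{thn:2}, and $h=M-c$ with $m^2/d\leq c\leq m$. We put $\kappa=\max(1,\lfloor d/2m\rfloor)$ and $\gamma_1=(1+\epsilon/2)\gamma$. Then $\kappa\gamma_1<1$ and
$$M\geq1000m^4,\qquad(\kappa+1)^n\geq1000m^3 .$$
For $n\geq24$ these follow from $M\geq\binom{2n}n$ and $\kappa+1\geq2$. For $n\leq23$ they follow from $d\geq320$ and $\kappa+1\geq160/m$.
\end{convention}

For $h$ points $x$ defined over $E$ and imposing independent conditions on $R_d$, put
$$\mu(x)=\sup_z\bigl(\gamma V(x,z)-A(z/E)\bigr)\geq0,$$
where $z$ runs over the $c$-tuples generic over $E$. By Lemma \ref{le:A} b) this does not depend on $E$. The quantity that governs the canonical class is
$$\cA(x)=A(x)-V(x)+\Bigl(\frac1\gamma-1\Bigr)\mu(x).$$

\begin{proposition}\label{pro:disc}
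Let $x=x_G$ for a prime divisor $G$ over $\Sym^h\P^n$. Then $\cA(x)\geq1$. If $cd>m^2$ and $\cA(x)=1$, then $\mu(x)=0$.
\end{proposition}

The group $PGL_m$ acts generically freely on $\Sym^h\P^n$. Let $\mathcal Q$ be its field of invariants and $E_0$ the algebraic closure of $\mathcal Q(t)$. We first move $x$ into the open set of Theorem \ref{th:lct} and gain an additive constant. The argument uses the integrality of $\ord_G$, in the manner of the Reid--Tai criterion, \cite{Re}.

\begin{lemma}\label{le:one}
Assume that $\ord_G$ is nontrivial on $\mathcal Q$. Then $x$ is projectively equivalent to a configuration $x^1$ over $E_0$ with the following property. If $g_0$ is a Gauss matrix and $x'=g_0x^1$, then
$$A(x',z)\geq1+\gamma_1V(x',z)\quad\text{for every $c$-tuple $z$ generic over $\E\gen{x'}$.}$$
\end{lemma}
\begin{proof}
Let $\K\subset E_0$ be the strict henselization of $\mathcal Q(t)$. It has value group $\Z$ and trivial Brauer group, and $E_0=\bigcup\K(t^{1/r})$. The orbit of $x$ is a $PGL_m$-torsor, so it has a $\K$-point. This is a Galois stable configuration $x^0$ over $E_0$, which we represent by a Galois stable set of vectors.

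For $s\in\Q^h$ consider
$$\min_{|I|=m}\Bigl(v(\det x^0_I)+\sum_{i\in I}s_i\Bigr)-\frac mh\sum_{i=1}^h s_i .$$
This function is concave, piecewise linear, Galois invariant and bounded above. So it has a Galois invariant maximum point $s$. Let $\Gamma$ be the lattice spanned by the vectors $t^{s_i}x_i^0$. Each hyperplane of $\bar\Gamma$ misses at least $h/m$ of their reductions, since otherwise slightly increasing the corresponding $s_i$ would increase the function.

The lattice $\Gamma$ is Galois invariant. After a change of coordinates over $\K$, it is spanned by the coordinate vectors multiplied by powers $t^{w_0},\ldots,t^{w_n}$. Let $x^1$ be $x^0$ written in this basis. Removing fewer than $h/m$ points from $\bar x^1$ leaves a spanning set. So $\bar x^1$ contains at least $h/m^2\geq q$ disjoint bases, and Theorem \ref{th:lct} gives $A(x',z)\geq(1+\epsilon)\gamma V(x',z)$. This implies the lemma as soon as
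\begin{equation}\label{eq:deep}
A(x')\geq3/\epsilon=600m^3 .
\end{equation}

The number $A(x')$ is the colength of the lattice spanned by $\D(E_0/\E)x^1$ and $\mathfrak{gl}_m(O)x^1$. Call a tangent vector rational if it is Galois invariant in the coordinates of $x^0$. The module $\D(E_0/\E)$ has a basis preserving $\K$, and this gives rational vectors. Each elementary matrix gives a rational vector after multiplication by some $t^\theta$ with $0\leq\theta<1$. So the integral rational vectors span a lattice of colength at most $A(x')+m^2$, and at most $A(x')$ if $w=0$.

A Galois orbit of $\ell$ points contributes at least $n(\ell-1)/2$ to this colength. Indeed, in each affine coordinate the components of an integral rational vector are, up to fixed roots of unity, the conjugates of an element of $t^\theta O_{\K(t^{1/\ell})}$ for a fixed $\theta\geq0$, and $\sum_{i<\ell}i/\ell=(\ell-1)/2$. So if $N'$ points are not $\K$-rational, together they contribute at least $3N'/4$.

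\begin{case}[$w_i-w_j\notin\Z$ for some $i,j$]
At least $h/m-N'$ rational points have a unit as $i$-th coordinate in $x^1$. Each contributes the fractional part of $w_i-w_j$, through the ratio of its $j$-th and $i$-th coordinates. The same holds with $i$ and $j$ exchanged, and the two fractional parts add up to $1$. Hence
$$A(x')+m^2\geq\tfrac34N'+\max(0,h/m-N')\geq 3h/4m,$$
which gives (\ref{eq:deep}).
\end{case}

In the remaining cases we may take $w=0$. Then $v$ is integer valued on the field generated over $\C$ by the points of $x'$ that come from rational points.

\begin{case}[a nonzero form vanishing at $\bar x'$ has threshold less than $1/\kappa$]
By Lemma \ref{le:count}, the centre of the $h-N'$ rational points has codimension at least $(\kappa+1)^n-2n-N'$. By integrality and Lemma \ref{le:A} c), their number $A$ is at least this codimension. Adding the other points, we get $A(x')\geq\frac34((\kappa+1)^n-2n)$, which gives (\ref{eq:deep}).
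\end{case}

\begin{case}[all nonzero forms vanishing at $\bar x'$ have threshold at least $1/\kappa$]
List the points of $x'$ in any order, followed by those of $z$. Let $a_j$ and $v_j$ be the increments of $A$ and $V$ at the $j$-th point. The reduction of the linear system in (\ref{eq:V}) has a member vanishing at $\bar x'$, so its general member has threshold at least $1/\kappa$. By Lemma \ref{le:A} f),
$$a_j-\gamma_1v_j\geq(1-\kappa\gamma_1)a_j\geq0 .$$
We must show that these terms add up to at least $1$. Let $\ell$ be the largest length of a Galois orbit.

Suppose $\ell=1$. Let $j$ be the first index such that $v$ is nontrivial on $\C(x'_1,\ldots,x'_j)$. It exists because $v$ is nontrivial on $\mathcal Q$, and $a_j\geq1$ by integrality. The previous points are general and at most $M-2$ in number, so they lie on two hypersurfaces of degree $d$ meeting transversally. Hence $a_j\geq2v_j$. As $v_j$ is an integer, $a_j\geq v_j+1$.

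Suppose $2\leq\ell<n$, and put two conjugate points first. Their order of contact is $v_2\geq1/\ell$, and $a_2\geq nv_2$. So $a_2-v_2\geq(n-1)/\ell\geq1$.

Suppose $\ell\geq n$. Then $A(x')\geq\binom n2$. If $d\geq2m$ we have $1-\kappa\gamma_1\geq2/5$. Otherwise $n\geq24$ and $1-\kappa\gamma_1\geq1/2m$. In both cases $(1-\kappa\gamma_1)\binom n2\geq1$.
\end{case}
This exhausts the cases.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:disc}]
If $\ord_G$ is nontrivial on $\mathcal Q$, take $x^1$ and $x'$ from Lemma \ref{le:one}. Otherwise take for $x^1$ any representative of the orbit over the algebraic closure of $\mathcal Q$, and again put $x'=g_0x^1$. Let $\mu'=\mu(x')=\mu(x^1)$.

Let $u$ be a primitive matrix with $ux_i=t^{s_i}x_i^1$. It is a point of $\P^{m^2-1}$ generic over $E_0$. Put $b=v(\det u)$ and $s=\sum s_i$. Take Gauss vectors $z_1,\ldots,z_m$, and put
$$A_j=A(uz_1,\ldots,uz_j/E_0),\qquad\delta=V(x^1,uz_1,\ldots,uz_c).$$
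The equivariance of $\det_d$ and Lemma \ref{le:A} d) give
$$V(x)=\delta+ds-\sigma b,\qquad\mu(x)=\mu'+ms-hb .$$

The map $u$ sends $Dx$ to $Dx^1-(Du\,u^{-1})x^1$. The invariant volume form of $PGL_m$ has a pole of order $m$ along the determinant in $\P^{m^2-1}$. So the elements $Du\,u^{-1}$, with $D$ trivial on $E_0$, span a lattice of signed colength $A(u/E_0)-mb$ in $\mathfrak{pgl}_m(O)$. By (\ref{eq:ex}),
$$A(x)=A(x')+A(u/E_0)-mb+ms-hb .$$
Combining the three formulas,
\begin{equation}\label{eq:cA}
\cA(x)=A(x')+\Bigl(\frac1\gamma-1\Bigr)\mu'+\Theta-\delta,\quad\text{where }\Theta=A(u/E_0)+\Bigl(\frac{cd}m-m\Bigr)b .
\end{equation}

By symmetry and Lemma \ref{le:A} b), the increments of $A_j$ are nondecreasing, so $A_c\leq\frac cmA_m$. Enlarging $E_0$ by $u$ gives $A_m\leq mb$. Enlarging it instead by the $z_j$, and using Lemma \ref{le:A} c), gives $A_m\leq A(u/E_0)$. Since $cd\geq m^2$,
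$$A_c/\gamma\leq\frac{cd}{m^2}A_m\leq\Theta .$$

Suppose that $\ord_G$ is nontrivial on $\mathcal Q$. By definition $\gamma\delta\leq\mu'+A_c$. Lemma \ref{le:one} gives $A(x')\geq1+(\gamma_1/\gamma)\mu'$. Hence $\cA(x)\geq A(x')-\mu'\geq1$. If $\cA(x)=1$, then $\mu'=0$ and $A(x')=1$. In that case Lemma \ref{le:one} gives $\gamma_1\delta\leq A_c\leq\gamma\Theta$, and (\ref{eq:cA}) forces $\Theta=0$. For $cd>m^2$ this means $b=0$. Then $s=0$ and $\mu(x)=0$.

Suppose that $\ord_G$ is trivial on $\mathcal Q$. Then $x'$ is a Gauss point, so $A(x')=0$, and $\mu'=0$ by Theorem \ref{th:lct}. Thus $\cA(x)=\Theta-\delta$. The numbers $b$, $\delta$ and $A(u/E_0)$ are integers. The last is positive, being the log discrepancy of a divisor over $\P^{m^2-1}$. By Lemma \ref{le:count} with $\kappa=1$, every nonzero member of $I_{x^1}$ is log canonical, as $2^n-n\geq c$. By part i) of the same lemma, none vanishes on a hyperplane. Now (\ref{eq:V}) and Lemma \ref{le:A} f) give
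$$\delta\leq A_c\leq\tfrac cmA(u/E_0).$$

If $c<m$, integrality yields $\cA(x)\geq1+(\frac{cd}m-m)b$. Let $c=m$. If $b\geq2$, then $\cA(x)\geq(d-m)b\geq2$. If $b\leq1$, the $uz_j$ reduce to general points of $\P^n$ or of a hyperplane, so $\delta=0$ and $\cA(x)\geq1+b$. In all cases $\cA(x)\geq1$. For $cd>m^2$, equality forces $b=0$ and hence $\mu(x)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thn:2}]
Apply the result of Kawamata and Ambro to the projection $(\P^n)^M\to(\P^n)^h$, with boundary $\gamma$ times the divisor of $\det_d$. The log canonical class is trivial, and the pair is klt over the generic point by Theorem \ref{th:lct}. By Lemma \ref{le:A} a) and e), we have $\tau_G=A(x_G)-\mu(x_G)$. So $mH-\sum\mu(x_G)G$ is nef on a high model of $(\P^n)^h$. Since $\mu$ scales with the valuation, pushing forward to $S$ shows that
$$\mathcal M=m\pi^*H-\sum_{G\subset S}\mu(x_G)G$$
is pseudoeffective. For any rational $\eta$ we can rewrite (\ref{eq:K}) as
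$$K_S+\det\mathcal I^\vee\sim_\Q\Bigl(\frac1\gamma-1-\eta\Bigr)\mathcal M+\eta m\pi^*H+\sum_G\bigl(\cA(x_G)-1-\eta\mu(x_G)\bigr)G .$$
The sum is finite. By Proposition \ref{pro:disc}, taking $\eta=0$ shows that this class is pseudoeffective. If $cd>m^2$, a small $\eta>0$ shows that it is big.

The varieties $Y_F$ sweep out $S$. So for very general $F$ the canonical class of every component of $Y_F$ is pseudoeffective, and it is big if $cd>m^2$. The components are therefore not uniruled, and they are of general type if $cd>m^2$. Both properties are invariant in smooth families, so they hold for general $F$.

This proves a) for $h\geq h_1:=M-m$. Let $h<h_1$, with $\Vh{h}$ nonempty. Take very general $L_1,\ldots,L_{h_1}$. Let $F$ be the sum of the first $h$ powers and $F_1$ the sum of all of them. Adding the last $h_1-h$ points maps the component of $\Vh{h}$ through the given decomposition birationally onto a subvariety through a very general point of $VSP(F_1,h_1)$. Such a subvariety is of general type. By monodromy so are all components.

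In case b) we have shown that no component is uniruled. The remaining assertions are part of Theorem \ref{th:RC} below.
\end{proof}

\section{Rational Connectedness}\label{sec:rc}

We now fibre $\Vh{h}$ by projective equivalence of the points. The fibres are complete intersections in the space of matrices, and the threshold is the value at which they stop being Fano. For a subspace $I\subset R_d$ put
$$\Phi(F,I)=\{[u]\in\P^{m^2-1}\ |\ F(\alpha\circ u)=0\ \text{ for all }\alpha\in I\}.$$

\begin{lemma}\label{le:ci}
Let $n,d\geq2$ and $1\leq c\leq n$. Assume that $(F=0)$ is smooth and that $I$ is general of dimension $c$. Then $\Phi(F,I)$ is an irreducible complete intersection of $c$ hypersurfaces of degree $d$. It has canonical singularities and meets $PGL_m$.
\end{lemma}
\begin{proof}
The equations are $c$ general members of a linear system. Let $\mathfrak f$ be its base ideal. Taking $\alpha=\ell^d$, we see that $\mathfrak f$ contains the value of the polynomial $F$ at any linear combination $\ell u$ of the rows of $u$. So the base locus is a proper subset of the irreducible variety where all rows lie on $(F=0)$. It has codimension at least $m+1\geq c+2$. By Bertini's theorem, $\Phi(F,I)$ is a complete intersection, smooth in codimension one, and it meets $PGL_m$. It is therefore normal and irreducible.

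At a base point choose a basis $\ell_0,\ldots,\ell_n$ with all $\ell_iu\neq0$. The corresponding $m$ elements of $\mathfrak f$ have independent differentials. So on a log resolution of $\mathfrak f$, every exceptional divisor $G$ has log discrepancy $a_G\geq m\ord_G\mathfrak f$. The strict transform of $\Phi(F,I)$ is smooth. Its discrepancies are the integers $a_G-c\ord_G\mathfrak f-1$. They are greater than $-1$, hence nonnegative.
\end{proof}

\begin{theorem}\label{th:RC}
Let $n,d\geq2$ and $h=M-c$ with $0\leq c\leq n$. Then $\Vh{h}$ is irreducible. It is rationally connected if $cd<m^2$, and it is not of general type if $cd=m^2$.
\end{theorem}
\begin{proof}
For $c=0$ the variety is birational to $\Sym^M\P^n$. Let $c\geq1$. For general $x\in(\P^n)^h$ the space $I_x$ is general. So the conclusion of Lemma \ref{le:ci} holds for $(F,I_x)$ on a dense open set of pairs $(F,x)$, which we may take invariant under projectivities of $x$. Call these pairs good. If $(F,x)$ is good and $u\in\Phi(F,I_x)$ is invertible, then $(F,u^{-1}x)$ is good and $F(I_{u^{-1}x})=0$. The incidence variety is irreducible, so for general $F$ the good ordered decompositions are dense among all ordered decompositions. They form a variety $X_F$ of pure dimension $hn-c$.

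Consider
$$Z=\{(x,u)\in(\P^n)^h\times PGL_m\ |\ u^{-1}x\in X_F\}\cong X_F\times PGL_m .$$
The nonempty fibres of $Z\to(\P^n)^h$ are open subsets of the irreducible varieties $\Phi(F,I_x)$, of dimension $m^2-1-c$. Counting dimensions, every component of $Z$ dominates $(\P^n)^h$. Hence $Z$ is irreducible, and so is $\Vh{h}$.

The canonical bundle of $\Phi(F,I_x)$ is $\mathcal O(cd-m^2)$. If $cd<m^2$, the fibres are rationally connected by \cite{Zh}. Then $Z$ is rationally connected by \cite{GHS}, and so is $\Vh{h}$, which it dominates. If $cd=m^2$, the maps $u\mapsto u^{-1}x$ cover $\Vh{h}$ by generically finite images of positive dimensional varieties of Kodaira dimension zero. So it is not of general type.
\end{proof}

For $d\geq m$, the inequality $cd<m^2$ forces $c\leq n$. This proves Theorem \ref{thn:1}. For $d>m$, the equality $cd=m^2$ also forces $c\leq n$, and this completes the proof of Theorem \ref{thn:2} b).

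\begin{thebibliography}{99999}
\bibitem[AH]{AH} J. Alexander, A. Hirschowitz, \textit{Polynomial interpolation in several variables}, J. Algebraic Geom. {\bf 4} (1995), 201--222.
\bibitem[Am]{Am} F. Ambro, \textit{Shokurov's boundary property}, J. Differential Geom. {\bf 67} (2004), 229--255.
\bibitem[ABS]{ABS} R. Andreasson, R. J. Berman, L. Svensson, \textit{Gibbs polystability of Fano manifolds, stability thresholds and symmetry breaking}, arXiv:2511.16173.
\bibitem[Be]{Be} R. J. Berman, \textit{K\"ahler--Einstein metrics, canonical random point processes and birational geometry}, Proc. Sympos. Pure Math. {\bf 97.1}, Amer. Math. Soc., 2018.
\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer, R. Remmert, \textit{Non-Archimedean Analysis}, Springer, 1984.
\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \textit{Local positivity of ample line bundles}, J. Differential Geom. {\bf 42} (1995), 193--219.
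\bibitem[Fr]{Fr} G. Freudenburg, \textit{Algebraic Theory of Locally Nilpotent Derivations}, Springer, 2006.
\bibitem[Fu]{Fu} K. Fujita, \textit{On Berman--Gibbs stability and K-stability of $\Q$-Fano varieties}, Compos. Math. {\bf 152} (2016), 288--298.
\bibitem[GHS]{GHS} T. Graber, J. Harris, J. Starr, \textit{Families of rationally connected varieties}, J. Amer. Math. Soc. {\bf 16} (2003), 57--67.
\bibitem[IR]{IR} A. Iliev, K. Ranestad, \textit{$K3$ surfaces of genus 8 and varieties of sums of powers of cubic fourfolds}, Trans. Amer. Math. Soc. {\bf 353} (2001), 1455--1468.
\bibitem[Ko]{Ko} J. Koll\'ar, \textit{Singularities of pairs}, Proc. Sympos. Pure Math. {\bf 62.1}, Amer. Math. Soc., 1997, 221--287.
\bibitem[Ma]{Ma} A. Massarenti, \textit{Generalized varieties of sums of powers}, arXiv:1401.2059.
\bibitem[MM]{MM} A. Massarenti, M. Mella, \textit{Birational aspects of the geometry of Varieties of Sum of Powers}, arXiv:1010.1707.
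\bibitem[Mu1]{Mu1} S. Mukai, \textit{Fano $3$-folds}, London Math. Soc. Lecture Note Ser. {\bf 179} (1992), 255--263.
\bibitem[Mu2]{Mu2} S. Mukai, \textit{Polarized $K3$ surfaces of genus 18 and 20}, London Math. Soc. Lecture Note Ser. {\bf 179} (1992), 264--276.
\bibitem[RS]{RS} K. Ranestad, F.-O. Schreyer, \textit{Varieties of sums of powers}, J. Reine Angew. Math. {\bf 525} (2000), 147--181.
\bibitem[Re]{Re} M. Reid, \textit{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. {\bf 46.1}, Amer. Math. Soc., 1987, 345--414.
\bibitem[Zh]{Zh} Q. Zhang, \textit{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. {\bf 590} (2006), 131--142.
\end{thebibliography}
\end{document}
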